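\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Td}{\mathbb T^d}
\newcommand{\A}{\mathbb A}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\Ld}{\mathcal L^d}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm d}
\newcommand{\bs}{\bar\sigma}
\newcommand{\ol}{\overline}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dive}{div}

\title[Dynamic cohesive fracture]{Generic nonexistence and relaxation in dynamic cohesive fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}
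\subjclass[2020]{74R10, 74H20, 74H25, 74C05, 35Q74}
\keywords{Cohesive fracture, elastodynamics, unprescribed crack path, strength criterion, perfect plasticity, weak--strong uniqueness.}

\begin{document}
\begin{abstract}
We prove that Barenblatt's cohesive fracture model with inertia, finite strength, rigid unloading, and unprescribed crack path generically has no solution after the stress first reaches the strength. This holds in every dimension $d\ge2$, in antiplane shear and in linearized elasticity, for an open and dense set of the smooth periodic data that overload the body. The relaxed model, which admits diffuse cracking, has exactly one solution on a longer time interval. This solution is perfectly plastic and has no crack, although the cohesive law is softening. Both facts follow from a weak--strong uniqueness theorem, which shows that inertia and the rotation of the principal stress direction together prevent localization. An example with smooth data shows that cracks can nucleate when this direction does not rotate.
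\end{abstract}
\maketitle

\section{Introduction}
Cohesive zone models \cite{Bar} contain a criterion for the nucleation of cracks: a surface opens when the traction across it reaches the strength of the material. Together with Newton's law, this criterion is expected to determine when and where an intact body breaks, with no assumption on the crack path and no minimality principle. We show that, in dimension at least two and for generic data, the resulting problem ceases to have solutions at the moment when the first crack should appear.

\textbf{The broader context -- evolutions with unprescribed crack path.}
The existence theory for freely growing cracks is mostly quasistatic. For brittle materials it originates in \cite{FM,FL}; see \cite{BFM} for an overview. For cohesive materials in dimension $d\ge2$, the path had to be prescribed \cite{DMZ,CLO} until {\sc Crismale} and {\sc Friedrich} \cite{CF} constructed globally stable antiplane evolutions with arbitrary cracks. Their surface density $g$ has an activation threshold, $g(0^+)>0$, and nucleation is decided by global minimization. Their work leads to the question of what happens in Barenblatt's original regime $g(0^+)=0$, $g'(0^+)<\infty$. There a local stress criterion is available, so that inertia can take the place of global minimality.

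\textbf{The setting -- Barenblatt's model with inertia.}
Normalize the density and the strength $g'(0^+)$ to one. The displacement $u$ and the stress $\sigma$ satisfy $\ddot u=\dive\sigma+f$, and Hooke's law holds away from the crack. On a crack with normal $\nu$ and opening $j$, a memory variable $\delta$ records the dissipated energy $g(\delta)$. For the \emph{cumulated opening} rule \cite{CLO} one has
\begin{equation}\label{law}
\dot\delta=|\partial_t j|,\qquad |\sigma\nu|\le g'(\delta),\qquad \sigma\nu\cdot\partial_tj=g'(\delta)\dot\delta .
\end{equation}
In antiplane shear we also treat the \emph{maximal opening} rule $\delta(t)=\sup_{s\le t}|j(s)|$ of \cite{DMZ,CF}. Under both rules a small decrease of the traction leaves the opening unchanged, and we speak of rigid unloading. Since every surface is a potential crack with $\delta=0$, the stress must obey the \emph{strength criterion}
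\begin{equation}\label{strength}
|\sigma\nu|\le1\quad\text{a.e., for every unit vector }\nu ,
\end{equation}
cf.\ \cite{CLM,DMG}. Criteria of this type govern the insertion of cracks in cohesive element methods \cite{CO}.

\textbf{State-of-the-art for dynamic crack evolutions.}
Dynamic cohesive evolutions are known to exist on a prescribed interface, see for instance \cite{NS}. For brittle cracks under a priori constraints we refer to \cite{DLT}, and for dynamic phase-field models with a strength to \cite{HVCL}. The work closest to ours is by {\sc Larsen} and {\sc Slastikov} \cite{LS}. In one dimension they prove existence when finitely many potential crack points are fixed, and they show that without this restriction some initial data require a relaxation if $g'(0^+)<\infty$. In statics, relaxation produces a diffuse strain of linear cost \cite{BBB}, as in perfect plasticity, whose dynamics is well posed \cite{AL}. On the other hand, softening favors the concentration of this strain on cracks \cite{DMG}, and in a softening bar localization is instantaneous \cite{BB}. To our knowledge, for $d\ge2$ it was not known whether the model can be solved past nucleation for typical data, nor whether its relaxation determines the motion.

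\textbf{The present paper.}
We answer both questions for periodic bodies. For generic smooth data, no solution exists beyond the first time $t_0$ at which the elastic stress reaches the strength (Theorems \ref{main} and \ref{generic}). Of the cohesive law we retain only \eqref{strength} and the energy inequality. The cracks may be dense and of infinite area, and the displacement may be unbounded. In the same weak class, the relaxed problem has a unique solution for some time after $t_0$, and this solution has no crack. More generally, a Lipschitz solution of perfect plasticity is the only relaxed solution for as long as its critical plane keeps rotating (Theorem \ref{ws}). This fails without rotation (Theorem \ref{example}).

We do not treat laws with elastic unloading, such as those of \cite{CO,NS}, laws without memory, nucleation at a boundary, or the quasistatic problem with finite strength.

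\textbf{Proof strategy.}
We construct a Lipschitz plastic solution past $t_0$ and compare an arbitrary solution with it by the relative energy method \cite{Daf,DiP}. Softening produces a term of the wrong sign: a crack of opening $h$ dissipates about $h^2$ less per unit area than the same amount of diffuse strain. A trace inequality would control this gain on a fixed surface, but here the cracks can be arbitrarily close to each other.

The main observation is that the crack normal is fixed while the direction of maximal traction turns. A crack that needs a time $\tau$ to open by $h$ therefore wastes an energy of order $h\tau^2$, and it is profitable only if $\tau\lesssim\sqrt h$. Nearly all cracks open in the same sense. Hence such a fast opening cannot be cancelled by neighboring cracks, and it forces a fluctuation of the velocity. It follows that the gain from the cracks with opening in $(h,2h]$ is bounded by a time integral of the relative energy, uniformly in $h$. Summing over dyadic $h$ costs a logarithm, which is still sufficient for uniqueness, as in Yudovich's argument \cite{Yud}.

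Since $g$ may be bounded, large openings need a separate argument. We handle them by testing with bounded functions of the displacement which have symmetric gradient. Such fields were used for lower semicontinuity in \cite{FPS}; ours are designed to respect the strength criterion.

\textbf{Outline of the paper.}
Section \ref{sec:main} contains the definitions and the results, and Section \ref{sec:prel} some preliminaries. The central estimate is proved in Section \ref{sec:core}, and the theorems are deduced in Section \ref{sec:proof}. The example is constructed in Appendix \ref{sec:ex}.

\textbf{Notation.}
We work on $\Td=\R^d/\Z^d$, $d\ge2$, with displacements in $\R^m$ and strains in a space $X\subset\R^{m\times d}$. In the \emph{antiplane case} $m=1$ and $X=\R^{1\times d}$. In the \emph{vectorial case} $m=d$ and $X=\R^{d\times d}_{\rm sym}$. The orthogonal projections of $Du$ and $a\otimes\nu$ onto $X$ are denoted by $Eu$ and $a\odot\nu$, and $BD$ is the space of $u\in L^1$ for which $Eu$ is a finite measure. We write $\|\tau\|$ for the operator norm of a matrix and
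\[
H(p):=\max\{\tau:p\ \colon\ \tau\in X,\ \|\tau\|\le1\}
\]
for the dual norm on $X$. Note that $H(a\odot\nu)=|a|$ if $|\nu|=1$. The norm and the scalar product of $L^2(\Td)$ are $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$, and $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis.

\section{Setting and main results}\label{sec:main}
The material is isotropic: its compliance $\A\colon X\to X$ is the identity in the antiplane case, and the inverse of a positive definite Lam\'e tensor $e\mapsto\lambda_{L}(\operatorname{tr}e)\Id+2\mu_{L}e$ in the vectorial case. The surface density $g\colon[0,\infty)\to[0,\infty)$ is nondecreasing and satisfies, for some $C_g>0$,
\begin{equation}\label{g}
s-C_gs^2\le g(s)\le s\qquad\text{for all }s\ge0 .
\end{equation}
This includes linear and exponential softening as well as Dugdale's law.

The data are smooth. They consist of an initial displacement $u_0$ and velocity $v_0$, a body force $f$, and an imposed strain $F\colon[0,T]\times\Td\to X$. The latter represents a thermal strain or a strain applied to the period cell, and $f=F=0$ is allowed. The body is initially intact.

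\begin{definition}[Crack history]\label{def:hist}
A \emph{crack history} $(K,\mu,p,\delta)$ on $[0,T]$ consists of a countably $\Hd$-rectifiable Borel set $K\subset\Td$ with Borel unit normal $\nu$, a measure $\mu=\Hd|_K+\mu_0$ with $\mu_0\ge0$ finite and $\mu_0(K)=0$, and Borel functions $p$, $\delta$ on $[0,T]\times\Td$ with values in $X$ and $[0,\infty)$. We require that $p(0)=0$, $\delta(0)=0$, that $\delta$ is nondecreasing in time with $\delta(T)\in L^1(\mu)$, that $p=j\odot\nu$ on $K$ for some $\R^m$-valued $j$, and that one of the following rules holds:
\begin{itemize}
\item[(C)] $H(p(t,x)-p(s,x))\le\delta(t,x)-\delta(s,x)$ for all $s\le t$ and all $x$;
\item[(M)] $m=1$, the inequality in (C) holds for $x\notin K$, and $|j|\le\delta$ on $K$.
\end{itemize}
The \emph{dissipated energy} is $\mathcal D(t):=\int_Kg(\delta(t))\di\Hd+\int\delta(t)\di\mu_0$.
\end{definition}
The set $K$ collects the cracks present at any time. The measure $p\mu_0$ is the diffuse strain, which may have a Cantor part.

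\begin{definition}[Solutions]\label{def:sol}
A \emph{motion} on $[0,T]$ consists of a crack history, a displacement $u\in W^{1,\infty}(0,T;L^2)$, and a bounded Borel map $\sigma\colon[0,T]\to L^2(\Td;X)$ such that
\begin{equation}\label{motion}
\ddot u=\dive\sigma+f,\qquad Eu(t)=(\A\sigma(t)-F(t))\Ld+p(t)\mu\quad\text{for all }t,
\end{equation}
in the sense of distributions, and $u(0)=u_0$, $\dot u(0)=v_0$. Here $\dot u$ is taken weakly continuous in time. Put $\mathcal E:=\frac12\|\dot u\|_2^2+\frac12\langle\A\sigma,\sigma\rangle$. A motion is a \emph{relaxed solution} if it satisfies
\begin{itemize}
\item[(a)] \emph{Strength criterion}: $\|\sigma\|\le1$ a.e.
\item[(b)] \emph{Energy inequality}: for all $t\in[0,T]$,
\begin{equation}\label{energy}
\mathcal E(t)+\mathcal D(t)\le\mathcal E(0)+\int_0^t\big(\langle f,\dot u\rangle+\langle\sigma,\dot F\rangle\big)\di s .
\end{equation}
\end{itemize}
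A \emph{Barenblatt solution} is a relaxed solution with $\mu_0=0$.
\end{definition}
For regular solutions of \eqref{law}, equality holds in \eqref{energy}. Asking for less only strengthens the statements of nonexistence and uniqueness below.

Let $(u^e,\sigma^e)$ be the smooth \emph{elastic solution}, which solves \eqref{motion} with $p=0$ and the same data. We say that the data \emph{overload} the body if
\[
\max_{\Td}\|\sigma^e(0,\cdot)\|<1<\max_{[0,T]\times\Td}\|\sigma^e\| .
\]
The \emph{first yield time} $t_0\in(0,T)$ is then the least $t$ with $\max_x\|\sigma^e(t,x)\|=1$. Call $\tau\in X$ \emph{simple} if the largest eigenvalue of $\tau^{\mathsf T}\tau$ is simple, and let $n(\tau)$ be a corresponding unit eigenvector. It is the normal of the plane of maximal traction. Near a simple matrix, $\|\cdot\|$ is smooth and $n$ can be chosen smooth. Overloading data are called \emph{nondegenerate} if, at every point $(t_0,x)$ where $\|\sigma^e\|=1$,
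\begin{equation}\label{nondeg}
\sigma^e\text{ is simple},\qquad \partial_t\|\sigma^e\|>0,\qquad\partial_t\,n(\sigma^e)\ne0 .
\end{equation}

\begin{theorem}[Nonexistence and relaxation]\label{main}
For nondegenerate overloading data there is $T_0\in(t_0,T]$ such that the following holds.
\begin{itemize}
\item[(i)] There is no Barenblatt solution on $[0,T']$ for any $T'\in(t_0,T]$.
\item[(ii)] There is a relaxed solution on $[0,T_0]$, and $(u,\sigma)$ is the same for all relaxed solutions. Its velocity and stress are Lipschitz continuous, and $\delta(T_0)=0$ $\Hd$-a.e.\ on $K$.
\end{itemize}
\end{theorem}

\begin{theorem}[Genericity]\label{generic}
Fix $f$ and $F$. The nondegenerate pairs $(u_0,v_0)$ are open and dense, for the $C^\infty$ topology, in the open set of overloading pairs.
\end{theorem}
The last set is nonempty if $F(0)=0$: take $u_0=0$ and a large multiple of a nonconstant $v_0$.

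The solution in Theorem \ref{main}(ii) is of the following kind. A \emph{regular plastic solution} is a triple $(\bar u,\bs,\bar p)$ with $\bar v:=\dot{\bar u}$ and $\bs$ Lipschitz on $[0,T]\times\Td$, $\dot{\bar p}\in L^\infty$, initial values $(\bar u,\bar v,\bar p)(0)=(u_0,v_0,0)$, and
\begin{equation}\label{plast}
\dot{\bar v}=\dive\bs+f,\qquad E\bar u+F=\A\bs+\bar p,\qquad\|\bs\|\le1,\qquad\bs:\dot{\bar p}=H(\dot{\bar p}) .
\end{equation}
It is a relaxed solution with $K=\emptyset$, $\mu_0=\Ld$, $p=\bar p$, $\delta=\int_0^tH(\dot{\bar p})\di s$, and equality in \eqref{energy}.

\begin{definition}[Rotating stress]\label{def:rot}
A Lipschitz field $\bs\colon[0,T]\times\Td\to X$ with $\|\bs\|\le1$ is \emph{rotating} if there are $c_R,T_R>0$ such that
\begin{equation}\label{rot}
|\bs(s,x)\nu|+|\bs(t,x)\nu|\le2-c_R|t-s|^2\qquad\text{for all }x\in\Td,\ |\nu|=1,\ |t-s|\le T_R,
\end{equation}
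and if, in the vectorial case, $1$ and $-1$ are nowhere both eigenvalues of $\bs$.
\end{definition}
Thus no material plane remains critical. The condition is a restriction only near $\{\|\bs\|=1\}$.

\begin{theorem}[Weak--strong uniqueness and stability]\label{ws}
Let $(\bar u,\bs,\bar p)$ be a regular plastic solution on $[0,T]$ with rotating stress.
\begin{itemize}
\item[(i)] Every relaxed solution on $[0,T]$ satisfies $u=\bar u$, $\sigma=\bs$, and $\delta(T)=0$ $\Hd$-a.e.\ on $K$.
\item[(ii)] There are $C,\alpha>0$ with the following property. Let $\eps\in[0,1]$. Suppose that a motion with rule {\rm(C)} satisfies, for all $t$, inequality \eqref{energy} with $\eps$ added to the right-hand side, and
\begin{equation}\label{weakstrength}
\int_0^t\langle\sigma-\bs,\dot{\bar p}\rangle\di s\le\eps .
\end{equation}
Then
\[
\sup_{t\le T}\big(\|\dot u(t)-\bar v(t)\|_2^2+\|\sigma(t)-\bs(t)\|_2^2\big)+\int_K\min\{\delta(T),1\}^2\di\Hd\le C\eps^\alpha .
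\]
\end{itemize}
\end{theorem}
No smallness of $T$, of $C_g$, or of the plastic strain is assumed. By \eqref{plast}, the strength criterion implies \eqref{weakstrength} with $\eps=0$.

\begin{remark}\label{rem}
(i) Consider a sequence of motions with rule (C) which satisfy \eqref{energy}, and suppose that all weak $L^2$ limit points of their stresses satisfy the strength criterion. This is the natural consistency requirement for schemes in which cracks are confined to finer and finer families of surfaces. The left-hand sides of \eqref{weakstrength} are equi-Lipschitz in $t$, so \eqref{weakstrength} holds with $\eps\to0$. In the situation of Theorem \ref{ws}, the sequence therefore converges strongly to the plastic solution.

(ii) The strength criterion enters only through \eqref{weakstrength}. If the first yield is tensile, that is, the critical eigenvalue in \eqref{nondeg} is $+1$ at every point, then $\dot{\bar p}$ will be a nonnegative multiple of $n\otimes n$. It then suffices to assume Rankine's criterion $\sigma\le\Id$. In this case Theorem \ref{main}(i) also applies to models with non-interpenetration, or with any dissipation larger than $\mathcal D$.
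\end{remark}

The last result shows that neither genericity nor rotation can be dispensed with.
\begin{theorem}[Nucleation without rotation]\label{example}
Consider the antiplane case with $g'(s)=(1-s)^+$. There are smooth overloading data on some interval $[0,T]$ which admit both a regular plastic solution and a Barenblatt solution. The latter has open cracks at every time $t>t_0$, and satisfies \eqref{law} and equality in \eqref{energy}.
\end{theorem}

\section{Preliminaries}\label{sec:prel}
\subsection{A chain rule}
For $\zeta\in BD$ let $\zeta^\pm$ be the one-sided limits on the jump set $J_\zeta$. At Lebesgue points we let both be the Lebesgue value, and elsewhere we set them equal to zero. We use two facts from \cite{ACDM}, which are classical for $m=1$. First, $|E\zeta|$-a.e.\ point is a Lebesgue point or a jump point. Second, the restriction of $E\zeta$ to a countably rectifiable set $K$ is $(\zeta^+-\zeta^-)\odot\nu\,\Hd|_{K\cap J_\zeta}$. For a continuous function $\phi$ on $\R^m$ we write
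\[
\ol{\phi(\zeta)}:=\int_0^1\phi\big((1-r)\zeta^-+r\zeta^+\big)\di r .
\]
If $\zeta$ depends continuously on time in $L^1$, this is a Borel function of $(t,x)$.

A \emph{flux} is a map $\Phi\in C^1(\R^m;\R^d)$ whose gradient $\nabla\Phi=(\partial_i\Phi_k)_{ik}$ is bounded and takes values in $X$. The next lemma is known, cf.\ \cite{ACM}; we recall its proof.

\begin{lemma}\label{chain}
Let $\zeta\in BD$. For every flux $\Phi$ and $h>0$,
\[
\dive\big(h\Phi(\zeta/h)\big)=\ol{\nabla\Phi(\zeta/h)}:E\zeta .
\]
If $E\zeta|_K=j\odot\nu\,\Hd|_K$, then outside an $\Hd$-null subset of $K$, independent of $\Phi$ and $h$,
\begin{equation}\label{jumpbound}
\big|\ol{\nabla\Phi(\zeta/h)}:(j\odot\nu)\big|\le2h\sup|\Phi| .
\end{equation}
\end{lemma}
\begin{proof}
We may take $h=1$. Let $\rho_k(x)=k^d\rho_1(kx)$ be radial mollifiers and $\zeta_k=\rho_k*\zeta$. Since $\nabla\Phi\in X$, for smooth $\varphi$ we have
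\[
-\int\nabla\varphi\cdot\Phi(\zeta_k)\di x=\int\rho_k*\big(\varphi\nabla\Phi(\zeta_k)\big):\mathrm dE\zeta .
\]
The last integrand is bounded, and it tends to $\varphi\ol{\nabla\Phi(\zeta)}$ at Lebesgue points. The same is true at a jump point $x$. Indeed, $\zeta_k(x+y/k)\to\zeta^-+r(y)(\zeta^+-\zeta^-)$ with $r(y)=\int_{\{y'\cdot\nu<y\cdot\nu\}}\rho_1\di y'$, and $r$ maps $\rho_1\Ld$ to the Lebesgue measure on $[0,1]$. This proves the identity. At a.e.\ point of $K$ with $j\neq0$ we have $j=\zeta^+-\zeta^-$, and the left-hand side of \eqref{jumpbound} equals $|(\Phi(\zeta^+)-\Phi(\zeta^-))\cdot\nu|$.
\end{proof}

\subsection{Relative energy}
Given a crack history and a Lipschitz field $\bs$, define for every $x$ the work
\begin{equation}\label{work}
W(t,x):=\bs(t,x):p(t,x)-\int_0^t\dot{\bs}(s,x):p(s,x)\di s,\qquad\text{and set}\quad\Theta(t):=\mathcal D(t)-\int W(t)\di\mu .
\end{equation}
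Since $H(p)\le\delta$, the integral is finite. For a motion and a regular plastic solution we put $w:=u-\bar u$, $z:=\sigma-\bs$, and
\begin{equation}\label{R}
R:=\tfrac12\|\dot w\|_2^2+\tfrac12\langle\A z,z\rangle,\qquad\text{so that}\quad Ew=(\A z-\bar p)\Ld+p\mu,\quad R(0)=0 .
\end{equation}

\begin{lemma}\label{relative}
If a motion satisfies \eqref{weakstrength}, and \eqref{energy} up to $\eps$, then $R(t)+\Theta(t)\le2\eps$ for all $t$.
\end{lemma}
\begin{proof}
Test the second equation in \eqref{motion} with $\bs$ and with $\dot{\bs}$. If $\bs$ is smooth, this gives
\[
\langle\A\sigma,\bs\rangle\big|_0^t=\int_0^t\big(\langle\A\sigma,\dot{\bs}\rangle-\langle\dot u,\dive\bs\rangle+\langle\dot F,\bs\rangle\big)\di s-\int W(t)\di\mu .
\]
The identity extends to Lipschitz $\bs$ by mollification. Indeed, the time derivatives of the mollified fields converge weakly$^*$ in $L^\infty(0,T)$ for \emph{every} fixed $x$, so that dominated convergence applies with respect to $\mu$. Testing the first equation with $\bar v$ gives
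\[
\langle\dot u,\bar v\rangle\big|_0^t=\int_0^t\big(\langle\dot u,\dive\bs+f\rangle+\langle f,\bar v\rangle-\langle\sigma,\A\dot{\bs}+\dot{\bar p}-\dot F\rangle\big)\di s .
\]
Moreover, the time derivative of $\frac12\|\bar v\|_2^2+\frac12\langle\A\bs,\bs\rangle$ is $\langle f,\bar v\rangle+\langle\bs,\dot F-\dot{\bar p}\rangle$. Expanding $R$, we obtain $R(t)+\Theta(t)\le\eps+\int_0^t\langle z,\dot{\bar p}\rangle\di s$.
\end{proof}

\subsection{The work done on a single crack}
The function $q$ in the next lemma measures the part of $\delta$ that is not paid for by the work of $\bs$.

\begin{lemma}\label{loss}
Let $\|\bs\|\le1$ and $\|\bs(t,x)-\bs(s,x)\|\le L|t-s|$, with $LT\le\frac18$. For every crack history on $[0,T]$ there is a Borel function $q$ with $0\le q\le4\delta$ such that, for all $x$ and $s\le s'\le t$, writing $\Delta$ for increments from $s$ to $s'$:
\begin{itemize}
\item[(i)] $\delta(t)-W(t)\ge\frac18q(t)-L\int_0^tq$;
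\item[(ii)] $\bs(s'):\Delta p\ge(1-LT)\Delta\delta-q(s)-q(s')$ and $H(\Delta p)\le\Delta\delta+q(s)+q(s')$;
\item[(iii)] $\Delta\delta\,\min_{[s,s']}(1-|\bs\nu|)\le q(t)$ if $x\in K$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose first that rule (C) holds or that $x\notin K$. Then $W(t)$ is the Riemann--Stieltjes integral $\int_0^t\bs:\mathrm dp$. Hence $q:=\delta-W$ is nondecreasing and lies in $[0,2\delta]$. Also $|\Delta W-\bs(s'):\Delta p|\le LT\Delta\delta$, and $\Delta W\le\Delta\delta\max_{[s,s']}|\bs\nu|$ on $K$. The claims follow.

Now let $x\in K$ under rule (M). Orient $\nu$ so that $a:=\bs\nu$ satisfies $a(0)\ge0$, whence $a\ge-LT$. Write $p=\delta\odot\nu-r\odot\nu$ with $r=\delta-j\in[0,2\delta]$. The first case applies to $\delta\odot\nu$ and yields $q^\sharp(t)=\int_0^t(1-a)\di\delta$. Then $q:=q^\sharp+r$ satisfies (ii) and (iii). Moreover,
\[
\delta(t)-W(t)=q^\sharp(t)+a(t)r(t)-\int_0^t\dot a\,r\di s,\qquad q^\sharp(t)\ge\tfrac12\big(1-a(t)-LT\big)r(t) .
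\]
Thus $\frac12q^\sharp+ar\ge\frac14(1+3a-LT)r\ge\frac18r$, which gives (i).
\end{proof}

\section{A stability estimate for rotating stresses}\label{sec:core}
Throughout this section $\bs$ is a fixed rotating field, and $L$ is a Lipschitz constant in time as in Lemma \ref{loss}.

\subsection{Fluxes adapted to the strength criterion}
We split $\bs=A+B$. In the antiplane case, $A:=\bs$ and $B:=0$. In the vectorial case, $A$ is the identity times the mean of the largest and the smallest eigenvalue of $\bs$. Then $\theta:=(A,B)$ is a Lipschitz map into the vector space $Y:=X\times\{0\}$, respectively $Y:=\R\Id\times X$, and $\|A\|+\|B\|=\|\bs\|$. By Definition \ref{def:rot} and compactness, $\|B\|\le1-4\kappa$ for some $\kappa\in(0,\frac14]$. Hence
\begin{equation}\label{AB}
\tfrac12\|A\|+\|B\|\le1-2\kappa .
\end{equation}
For $\xi\in\R^m$ define
\[
\psi(\xi):=\sqrt{1+|\xi|^2},\qquad N(\xi):=\Id-D^2\psi(\xi),\qquad b(\xi):=\tfrac23\big(1-\psi(\xi)^{-3}\big).
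\]
Each eigenvalue of $N$ equals $1-\psi^{-1}$ or $1-\psi^{-3}$. Therefore
\begin{equation}\label{Nb}
\|N-b\,\Id\|\le\tfrac12b,\qquad 0\le b(\xi)\le\min\{\tfrac23,|\xi|,|\xi|^2\},\qquad|\xi-\nabla\psi(\xi)|\le|\xi|^2 .
\end{equation}
Choose $\chi\in C_c^\infty(\R^m;[0,1])$ with $\chi=1$ for $|\xi|\le2$ and $|\xi||\nabla\chi|+|\xi|^2\|D^2\chi\|\le\kappa/4$; a slowly varying function of $\log|\xi|$ will do. For $\theta'=(A',B')\in Y$ set
\[
\Phi(\theta',\xi):=(A')^{\mathsf T}\nabla\psi(\xi)+\nabla_\xi\big(\tfrac12\chi(\xi)B'\xi\cdot\xi\big),\qquad Z(\theta',\xi):=\nabla_\xi\Phi(\theta',\xi)-A'-B' ,
\]
where the second term of $\Phi$ is absent in the antiplane case. Each $\Phi(\theta',\cdot)$ is a flux, and $\Phi$, $Z$ are linear in $\theta'$.

\begin{lemma}\label{flux}
We have $|\Phi(\theta',\xi)|\le C|\theta'|$ and $|Z(\theta',\xi)|\le Cb(\xi)|\theta'|$. Moreover, at every $(t,x)$ and for all $\xi\in\R^m$ and $p\in X$,
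\begin{align}
N(\xi)A:p&\ge b(\xi)\big(\bs:p-(1-2\kappa)H(p)\big),\label{flux1}\\
Z(\theta,\xi):p&\le b(\xi)\big((1-\kappa)H(p)-\bs:p\big).\label{flux2}
\end{align}
\end{lemma}
\begin{proof}
The bound on $\Phi$ is clear. By \eqref{AB} and \eqref{Nb}, the matrix $b\bs-NA=(b\,\Id-N)A+bB\in X$ has norm at most $(1-2\kappa)b$. This is \eqref{flux1}. Next,
\[
Z(\theta',\xi)=-NA'-(1-\chi)B'+S,
\]
where $S$ contains the derivatives of $\chi$ and $\|S\|\le\frac\kappa2\|B'\|$. Both $S$ and $1-\chi$ vanish for $|\xi|\le2$, while $b\ge\frac12$ for $|\xi|\ge2$. Hence $\|S\|\le\kappa b\|B'\|$ and $0\le1-\chi\le2b$. This gives the bound on $Z$. It also shows that
\[
b\bs+Z(\theta,\xi)=(b\,\Id-N)A+\big(b-(1-\chi)\big)B+S
\]
has norm at most $(1-\kappa)b$, which is \eqref{flux2}.
\end{proof}

\subsection{The main estimate}
Crack histories and the quantities in \eqref{work} are defined on any interval by translating time.

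\begin{proposition}\label{core}
Given $P,D>0$, there are $T_*,C_*>0$, depending only on $d,\A,C_g,\bs,P,D$, with the following property. Consider a crack history on an interval $[t_1,t_2]\subset[0,T]$ of length at most $T_*$, with $\mathcal D\le D$. Let $w\in W^{1,\infty}(t_1,t_2;L^2)$ with $\dot w$ weakly continuous, let $z\colon[t_1,t_2]\to L^2(\Td;X)$ be bounded and Borel, and let $|\dot{\bar p}|\le P$. Assume that $w(t_1)=0$, $\bar p(t_1)=0$, and that for some $\eps\ge0$ and all $t\in[t_1,t_2]$, with $R$ as in \eqref{R},
\begin{equation}\label{hyp}
Ew(t)=\big(\A z(t)-\bar p(t)\big)\Ld+p(t)\mu,\qquad\tfrac12R(t)+\Theta(t)\le\eps .
\end{equation}
Then, for all $t\in[t_1,t_2]$,
\[
R(t)+|\Theta(t)|+\int_K\min\{\delta(t),1\}^2\di\Hd\le C_*(\sqrt\eps+\eps).
\]
\end{proposition}

\begin{proof}
We take $t_1=0$ and require $T_*\le\min\{1,T_R\}$ and $LT_*\le\kappa/2$. Then Lemma \ref{loss} applies on $[0,t_2]$. Two parameters $0<\delta_0\le\min\{1,1/(2C_g)\}$ and $\Lambda\ge1$ will be fixed in Step 4. Positive constants $c,C$ depend only on $d,\A,C_g,\bs,P,D$, while $C'$ may also depend on $\delta_0$ and $\Lambda$.

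Let $\eta:=c_0\delta_0$, where $c_0\le1$ is a small constant chosen in Step 1. Define
\begin{gather*}
\Gamma(t):=\{x\in K\colon\delta(t,x)>\delta_0\},\qquad\beta(t):=\ol{b(w(t)/\eta)},\qquad\mathcal S(t):=\int_{K\setminus\Gamma(t)}\delta(t)^2\di\mu,\\
\mathcal M(t):=\int_{\Td\setminus\Gamma(t)}\big(q(t)+\beta(t)\delta(t)\big)\di\mu+\delta_0\,\mu(\Gamma(t)),\\
y(t):=\sup_{s\le t}\big(R(s)+\mathcal M(s)\big)^{1/2},\qquad\mathcal I(t):=y(t)\int_0^ty\di s .
\end{gather*}
The sets $\Gamma(t)$ increase with $t$, and $y$ is bounded since $\delta(t_2)\in L^1(\mu)$. Write $e:=\A z-\bar p$. For $s\le t$ we have $\|w(s)\|_2\le C\int_0^ty\le Cy(t)$, so that \eqref{Nb} gives
\begin{equation}\label{lot}
\|w(s)\|_2^2+\int b\big(w(s)/\eta\big)\big(|e(s)|+|\dot w(s)|\big)\di x\le C'\mathcal I(t).
\end{equation}

\emph{Step 1: Removing the large openings.} We claim that
\begin{equation}\label{step1}
c\,\mathcal M(t)\le\Theta(t)+C_g\mathcal S(t)+C'\mathcal I(t).
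\end{equation}
We correct the work by
\[
\widehat W(t):=\ol{Z(\theta(t),w(t)/\eta)}:p(t)-\int_0^t\ol{Z(\dot\theta,w/\eta)}:p\di s .
\]
The flux $\Xi(\theta',\xi):=\Phi(\theta',\xi)-(A'+B')^{\mathsf T}\xi$ has gradient $Z(\theta',\xi)$ and vanishes at $\xi=0$. For a smooth $Y$-valued field $\theta'$, Lemma \ref{chain} and linearity in $\theta'$ give, at each time,
\[
\int\ol{Z(\theta',w/\eta)}:\mathrm dEw=-\eta\sum_k\int\Xi_k(\partial_k\theta',w/\eta)\di x .
\]
We differentiate the right-hand side in time, use the same identity for $\dot\theta'$, and integrate over $[0,t]$. Approximating $\theta$ as in the proof of Lemma \ref{relative}, we obtain
\[
\int\widehat W(t)\di\mu=-\int Z\big(\theta(t),\tfrac{w(t)}\eta\big):e(t)\di x+\int_0^t\!\!\int\Big(Z\big(\dot\theta,\tfrac w\eta\big):e-\sum_k\dot w\cdot Z\big(\partial_k\theta,\tfrac w\eta\big)\mathbf e_k\Big)\di x\di s .
\]
By Lemma \ref{flux} and \eqref{lot}, it follows that $|\int\widehat W(t)\di\mu|\le C'\mathcal I(t)$.

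The sum $W+\widehat W$ is given by the formula for $\widehat W$ with $\nabla_\xi\Phi$ in place of $Z$. Hence \eqref{jumpbound} yields $|W(t)+\widehat W(t)|\le C\eta$ a.e.\ on $K$. Since $g(\delta_0)\ge\delta_0/2$, we can fix $c_0$ so that
\[
g(\delta(t))-W(t)-\widehat W(t)\ge\delta_0/4\qquad\text{a.e.\ on }\Gamma(t).
\]
Outside $\Gamma(t)$ we use \eqref{flux2} and $\bs(t):p(t)\ge W(t)-\frac\kappa2\delta(t)$ to find
\[
\widehat W(t)\le\beta(t)\big(\delta(t)-W(t)\big)-\tfrac\kappa2\beta(t)\delta(t)+C\int_0^t\beta\delta\di s .
\]
As $0\le\beta\le\frac23$, Lemma \ref{loss}(i) gives
\[
\delta(t)-W(t)-\widehat W(t)\ge\tfrac1{24}q(t)+\tfrac\kappa2\beta(t)\delta(t)-C\int_0^t(q+\beta\delta)\di s .
\]
We integrate both lower bounds and use \eqref{g} on $K\setminus\Gamma(t)$. Since $\Gamma(s)\subset\Gamma(t)$, the last term contributes at most $C\int_0^ty^2\le C\mathcal I(t)$. This proves \eqref{step1}.

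\emph{Step 2: Cracks that open quickly.} Fix $t$ and write $\Gamma=\Gamma(t)$. Let $0<h\le\delta_0$, and let $0\le s\le s'\le t$ with $s'-s\le3\Lambda\sqrt h$. Denoting by $\Delta$ the increment from $s$ to $s'$, we claim that
\begin{equation}\label{step2}
h^2\mu\big(\{x\in K\setminus\Gamma\colon\Delta\delta\ge h/2\}\big)\le h\big(Cy(t)^2+C'\mathcal I(t)\big)+C'y(t)\int_s^{s'}y .
\end{equation}
Freeze $A=A(s',\cdot)$. Let $\zeta\in BD\cap L^2$ with $E\zeta=e_\zeta\Ld+p_\zeta\mu$, and let $r>0$. Lemma \ref{chain}, applied to the fluxes $(A')^{\mathsf T}(\xi-\nabla\psi(\xi))$, gives
\[
\int\ol{N(\zeta/r)}A:\mathrm dE\zeta=-\int\dive A\cdot\big(\zeta-r\nabla\psi(\zeta/r)\big)\di x .
\]
On $K$, \eqref{jumpbound} applied to $(A')^{\mathsf T}\nabla\psi$ shows that $\ol{N(\zeta/r)}A:p_\zeta$ differs from $A:p_\zeta$ by at most $2r$. With \eqref{Nb} we deduce
\begin{equation}\label{static}
\Big|\int_{\Td\setminus\Gamma}\ol{N(\zeta/r)}A:p_\zeta\di\mu+\int_\Gamma A:p_\zeta\di\mu\Big|\le2r\mu(\Gamma)+C\int b(\zeta/r)|e_\zeta|\di x+\frac Cr\|\zeta\|_2^2 .
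\end{equation}
First take $r=\eta$ and $\zeta=w(s)$ or $\zeta=w(s')$. The first integrand is then bounded by $\frac32\beta\delta$, evaluated at the same time. Hence \eqref{lot} gives
\[
\Big|\int_\Gamma A:\Delta p\di\mu\Big|\le Cy(t)^2+C'\mathcal I(t).
\]
Next take $r=h$ and $\zeta=\Delta w$. We have $\|\zeta\|_2\le C\int_s^{s'}y\le C(s'-s)y(t)$ and $(s'-s)^2\le9\Lambda^2h$. Therefore
\[
\int b(\zeta/h)|\Delta e|\di x+\frac{\|\zeta\|_2^2}h\le C\,\frac{\|\zeta\|_2\,y(t)}h+P(s'-s)\frac{\|\zeta\|_2^2}{h^2}\le\frac{C'}h\,y(t)\int_s^{s'}y .
\]
The last estimate is where the time scale $\sqrt h$ matters. Now \eqref{static} yields
\begin{equation}\label{upper}
\int_{\Td\setminus\Gamma}\ol{N(\zeta/h)}A:\Delta p\di\mu\le Cy(t)^2+C'\mathcal I(t)+\frac{C'}h\,y(t)\int_s^{s'}y .
\end{equation}
To bound the integrand from below, put $Q:=q(s)+q(s')$. By \eqref{flux1} and Lemma \ref{loss}(ii),
\begin{equation}\label{lower}
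\ol{N(\zeta/h)}A:\Delta p+3Q\ge\kappa\,\ol{b(\zeta/h)}\,\Delta\delta+Q\ge0 .
\end{equation}
Consider a.e.\ point of $K$ with $\Delta\delta\ge h/2$. If $|\Delta j|<h/4$, then Lemma \ref{loss}(ii) gives $Q\ge h/8$. Otherwise $|\zeta^+-\zeta^-|\ge h/4$. Then at least half of the segment from $\zeta^-$ to $\zeta^+$ lies outside $\{|\xi|<h/16\}$, so that $\ol{b(\zeta/h)}\ge c$. In both cases the middle term of \eqref{lower} is at least $ch$. Since $\int_{\Td\setminus\Gamma}Q\di\mu\le2y(t)^2$, estimate \eqref{step2} follows from \eqref{upper}.

\emph{Step 3: Rotation and summation over the scales.} We claim that, for every integer $J\ge1$,
\begin{equation}\label{step3}
\mathcal S(t)\le C\big(\Lambda^{-2}+\sqrt{\delta_0}\big)y(t)^2+C'J\,\mathcal I(t)+C2^{-J}.
\end{equation}
For $h=2^{-i}\delta_0$, $1\le i\le J$, let $K_h:=\{x\in K\colon h<\delta(t,x)\le2h\}$ and $\tau:=\Lambda\sqrt h$. Consider the windows
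\[
I_k:=[(k-1)\tau,(k+2)\tau]\cap[0,t],\qquad k=0,\dots,\lfloor t/\tau\rfloor .
\]
There are at most $2h^{-1/2}$ of them, and a.e.\ time belongs to at most three. Call $x\in K_h$ \emph{fast} if $\delta(\cdot,x)$ increases by at least $h/2$ over some window. Summing \eqref{step2} over the windows, we see that the fast points of $K_h$ contribute to $\mathcal S(t)$ at most
\[
C\sqrt h\,y(t)^2+C'\mathcal I(t).
\]
Suppose that $x\in K_h$ is not fast, and let $t_x$ maximize $|\bs(\cdot,x)\nu(x)|$ on $[0,t]$. By \eqref{rot},
\[
1-|\bs(s,x)\nu(x)|\ge\tfrac12c_R|s-t_x|^2\qquad\text{for }s\in[0,t].
\]
The complement in $[0,t]$ of the window $I_{\lfloor t_x/\tau\rfloor}$ consists of at most two intervals, at distance at least $\tau$ from $t_x$. Over the closure of one of them $\delta$ increases by at least $h/4$. Lemma \ref{loss}(iii) gives
\[
q(t,x)\ge\tfrac18c_R\tau^2h\ge\tfrac1{32}c_R\Lambda^2\delta(t,x)^2 .
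\]
Hence the points that are not fast, for all $i$ together, contribute at most $C\Lambda^{-2}y(t)^2$. Finally, where $\delta(t)\le2^{-J}\delta_0$ we have $\delta(t)^2\le2^{1-J}g(\delta(t))$, so these points contribute at most $2^{1-J}D$. Summing over $i$ proves \eqref{step3}.

\emph{Step 4: Conclusion.} By \eqref{hyp} and \eqref{step1}, $R+\mathcal M\le C\eps+C\mathcal S+C'\mathcal I$. We insert \eqref{step3} and fix $\Lambda$ and $\delta_0$ so that the coefficient of $y^2$ is at most $\frac12$. Since $y$ and $\mathcal I$ are nondecreasing, we get $y(t)^2\le C(\eps+2^{-J})+C'J\,\mathcal I(t)$, and hence
\[
y(t)\le C(\eps+2^{-J})^{1/2}+C'J\int_0^ty\di s .
\]
The constants do not depend on $J$ or $T_*$. We decrease $T_*$ so that $8C'T_*\le\log2$. Gronwall's lemma then gives $y^2\le C(\eps+2^{-J})2^{J/4}$, and \eqref{step3} yields
\[
y^2+\mathcal S\le C'(\eps+2^{-J})2^{J/2}\qquad\text{for all }J\ge1 .
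\]
The infimum over $J$ is at most $C'(\sqrt\eps+\eps)$. The statement follows, because $\int_K\min\{\delta,1\}^2\di\Hd\le\mathcal S+y^2/\delta_0$, and $-C_g\mathcal S-C'y^2\le\Theta\le\eps$ by \eqref{step1} and \eqref{hyp}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}
\subsection{Weak--strong uniqueness}
\begin{proof}[Proof of Theorem \ref{ws}]
We prove both parts together, with $\eps=0$ in (i). The energy inequality and Gronwall's lemma give $\mathcal D\le D$, with $D$ depending only on the data. By Lemma \ref{relative}, $R+\Theta\le2\eps$.

To restart the evolution at a positive time we use $\hat g(s):=\max_{0\le r\le s}(r-2C_gr^2)$. This bounded, nondecreasing function satisfies \eqref{g} with $2C_g$, and $\hat g\le g$. For $r\le s$, \eqref{g} gives $g(a+s)-g(a)\ge r-C_g(a+r)^2$. Since also $g(a+s)\ge g(a)$, we obtain
\begin{equation}\label{ghat}
g(a+s)-g(a)\ge\hat g(s)-C\min\{a,1\}^2\qquad\text{for all }a,s\ge0 .
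\end{equation}
Let $T_*$ be given by Proposition \ref{core} for $\hat g$. Suppose that for some $t_1<T$ and $\eps_1\ge\eps$, with $\eps_1=0$ in case (i), we have
\begin{equation}\label{induction}
R+|\Theta|+\int_K\min\{\delta,1\}^2\di\Hd\le\eps_1\qquad\text{on }[0,t_1].
\end{equation}
This is true for $t_1=0$ and $\eps_1=\eps$. For $t\ge t_1$, subtract from $w,z,\bar p,p,\delta$ their values at $t_1$. The result is again a crack history. For rule (C) this is clear. In case (i) it holds for both rules after discarding a null set, since $\delta(t_1)=0$ and $p(t_1)=0$ a.e.\ on $K$.

Denote the new quantities, computed with $\hat g$, by primes. Then $W'=W-W(t_1)$, $\mathcal D'\le D$, and $R'\le2R+2\eps_1$. By \eqref{ghat} and \eqref{induction}, $\Theta'\le\Theta+C\eps_1$. Hence $\frac12R'+\Theta'\le C\eps_1$, and Proposition \ref{core} applies. Since $R\le2R'+2\eps_1$ and $\Theta'-C\eps_1\le\Theta\le2\eps$, it gives \eqref{induction} on $[0,\min\{t_1+T_*,T\}]$ with $C(\sqrt{\eps_1}+\eps_1)$ in place of $\eps_1$. After $k=\lceil T/T_*\rceil$ steps we obtain the theorem with $\alpha=2^{-k}$.
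\end{proof}

\subsection{The plastic solution after the first yield}
\begin{proposition}\label{local}
For nondegenerate overloading data there are $T_0\in(t_0,T]$ and a regular plastic solution on $[0,T_0]$ with rotating stress, such that $\dot{\bar p}\ne0$ a.e.\ in $\{\|\sigma^e\|>1\}$.
\end{proposition}
\begin{proof}
\emph{Step 1: Construction.} Let $G:=\{(t_0,x)\colon\|\sigma^e(t_0,x)\|=1\}$. By \eqref{nondeg}, near this compact set $\{\|\sigma^e\|=1\}$ is a smooth graph $t=\gamma(x)$. Since $\gamma\ge t_0$, we have $\nabla\gamma=0$ at the points of $G$. For simple $\tau$ with $\|\tau\|=1$, the gradient of the norm at $\tau$ is $\mathcal N(\tau):=\tau n(\tau)\otimes n(\tau)$, and $\tau:\mathcal N(\tau)=H(\mathcal N(\tau))=1$.

Near a point of $G$, parametrize the hypersurface $\{\|\tau\|=1\}\subset X$ locally as $\tau=\Sigma(\vartheta)$, and consider the system
\begin{equation}\label{sym}
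\dot v=\dive\Sigma(\vartheta)+f,\qquad D\Sigma(\vartheta)^{\mathsf T}\A\,D\Sigma(\vartheta)\,\dot\vartheta=D\Sigma(\vartheta)^{\mathsf T}(Ev+\dot F).
\end{equation}
It is symmetric hyperbolic, because $\vartheta'\mapsto(D\Sigma\,\vartheta')\mathbf e_k$ and $v'\mapsto D\Sigma^{\mathsf T}(v'\odot\mathbf e_k)$ are adjoint. It remains so near $G$ if $t-\gamma(x)$ is taken as the time variable. Smooth quasilinear symmetric hyperbolic systems with smooth Cauchy data have locally unique smooth solutions, see \cite{Kato}. We prescribe $(v,\Sigma(\vartheta))=(\dot u^e,\sigma^e)$ on the graph. By uniqueness, the local solutions define a smooth pair $(v^p,\sigma^p)$ in a neighborhood $U$ of $G$. The second equation in \eqref{sym} states that
\[
Ev^p+\dot F=\A\dot\sigma^p+\lambda\,\mathcal N(\sigma^p)
\]
for a smooth scalar function $\lambda$.

On $G$ the spatial derivatives are tangential to the graph. Thus $Ev^p=E\dot u^e$ and $\dot\sigma^p=\dot\sigma^e-\lambda\A^{-1}\mathcal N$ there. Since $\mathcal N:\dot\sigma^p=0$, we find
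\[
\lambda=\frac{\partial_t\|\sigma^e\|}{\A^{-1}\mathcal N:\mathcal N}>0\qquad\text{on }G .
\]
By isotropy, adding a small multiple of $\A^{-1}\mathcal N(\tau)$ to $\tau$ does not change $n(\tau)$. Hence $\partial_tn(\sigma^p)=\partial_tn(\sigma^e)\neq0$ on $G$. We shrink $U$ so that both stresses are simple in $U$ and, for the same local branch of $n$,
\begin{equation}\label{inU}
\lambda>0,\qquad\partial_tn(\sigma^p)\cdot\partial_tn(\sigma^e)>0\qquad\text{in }U .
\end{equation}
For $T_0$ close to $t_0$, the set $\mathcal P:=\{t\le T_0,\ \|\sigma^e\|\ge1\}$ is a compact subset of $U$. Define $(\bar v,\bs,\dot{\bar p})$ as $(v^p,\sigma^p,\lambda\mathcal N(\sigma^p))$ in $\mathcal P$ and as $(\dot u^e,\sigma^e,0)$ elsewhere. The velocities and stresses agree on the graph, so $\bar v$ and $\bs$ are Lipschitz. Integration in time gives \eqref{plast}.

\emph{Step 2: Rotation.} Where $\|\bs\|=1$ the stress is simple, so $1$ and $-1$ are not both eigenvalues. By compactness it suffices to prove \eqref{rot} near each point of $[0,T_0]\times\Td$. Outside $\mathcal P$ this is clear, since $\|\bs\|<1$. Near a point of $\mathcal P$, simplicity gives
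\[
1-|\bs\nu|\ge c\min_\pm|\nu\pm n(\bs)|^2 .
\]
By \eqref{inU}, the component of $\partial_tn(\bs)$ in a suitable fixed direction is locally bounded below by a positive constant. Hence $\min_\pm|n(\bs(t,x))\pm n(\bs(s,x))|\ge c|t-s|$ locally. The triangle inequality now gives \eqref{rot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (ii) follows from Proposition \ref{local} and Theorem \ref{ws}(i). For (i) we may assume $T'\le T_0$. By Theorem \ref{ws}(i) on $[0,T']$, a Barenblatt solution would satisfy $w=0$, $z=0$, and $p\mu=0$. Then \eqref{R} gives $\bar p=0$ on $[0,T']$. This is impossible, since the open set $\{t<T',\ \|\sigma^e\|>1\}$ is nonempty by \eqref{nondeg}.
\end{proof}

\subsection{Genericity}
\begin{proof}[Proof of Theorem \ref{generic}]
The elastic solution depends continuously on the data in $C^\infty$, so overloading is an open condition. Let a sequence of data converge to nondegenerate ones. The limit stress exceeds the strength immediately after $t_0$. Hence the first yield times converge, and the first yield points accumulate only at points where \eqref{nondeg} holds. Since \eqref{nondeg} is an open condition, this proves openness.

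For density, fix overloading data. At a given $(t,x)$, the values of $\nabla\hat u$, $\nabla\partial_t\hat u$, and $\nabla^2\hat u$ for a smooth elastic solution $\hat u$ with $f=F=0$ can be prescribed freely, by solving the Cauchy problem from time $t$. By compactness, a single finite-dimensional space $V$ of such solutions achieves this at all $(t,x)\in[0,T]\times\Td$. Write $\sigma=\sigma^e+\A^{-1}E\hat u$ for $\hat u\in V$.

Split $\{\|\tau\|=1\}$ into finitely many manifolds $M$, according to the multiplicities of the eigenvalues $\pm1$ in the vectorial case, and with a single $M$ in the antiplane case. Those consisting of simple matrices have codimension one in $X$, and the others have codimension at least two. On each $M$, the matrix $\mathcal N(\tau):=\tau\Pi(\tau)$ is smooth and nonzero, where $\Pi(\tau)$ is the orthogonal projection onto $\ker(\Id-\tau^{\mathsf T}\tau)$. At a first yield point, $|\sigma\nu|^2$ has a spatial maximum for every $\nu$ in this kernel. Summing over an orthonormal basis of the kernel, we get, for some $M$,
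\begin{equation}\label{critical}
\sigma\in M,\qquad\mathcal N(\sigma):\partial_k\sigma=0\quad\text{for }k=1,\dots,d .
\end{equation}
The last $d$ conditions are independent conditions on $\nabla^2\hat u$, because $\A^{-1}\mathcal N\ne0$. If $\sigma$ is simple, a failure of \eqref{nondeg} means in addition that $\partial_t\|\sigma\|=0$ or that $\partial_tn(\sigma)=0$. These are $1$ and $d-1\ge1$ independent conditions on $\nabla\partial_t\hat u$, respectively.

Consequently, the triples $(t,x,\hat u)$ corresponding to degenerate first yield points lie in finitely many submanifolds of $(0,T)\times\Td\times V$ of codimension at least $d+2$. Their dimension is less than $\dim V$, so their projections to $V$ are null sets. Almost every small $\hat u\in V$ therefore gives nondegenerate data.
\end{proof}

\appendix
\section{Nucleation without rotation}\label{sec:ex}
We construct parallel cracks which start from zero spacing and undergo infinitely many period doublings. At each doubling, every second active crack is unloaded by its neighbors and stops. This is the mechanism of Mott's theory of fragmentation \cite{Mott}.

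\begin{proof}[Proof of Theorem \ref{example}]
All functions depend only on $t$ and on $x=x_1$. We take $f=0$ and shift time so that the evolution starts at $t=-1$ and $t_0=0$. For $t<0$ let $u=0$ and $\sigma=F=(1-\exp(-t^{-2}))\mathbf e_1$.

\emph{Step 1: Reduction.} Let $\mathbf d_\xi$ be the Dirac mass at $\xi$. We shall find openings $\delta(t,\xi)$ at the dyadic points $\xi$, nondecreasing in $t$, and functions $S$ and $\lambda$ such that for small $t>0$
\begin{gather}
S_{xx}-S_{tt}=\lambda-\textstyle\sum_\xi\dot\delta(t,\xi)\,\mathbf d_\xi,\label{E1}\\
0\le S_t\le1,\qquad S_t(t,\xi)\ge\delta(t,\xi),\quad\text{with equality if }\dot\delta(t,\xi)>0 .\label{E2}
\end{gather}
Here $\lambda>0$ is smooth and vanishes to infinite order at $t=0$. Locally in $t>0$, the sum is finite and $S$ is piecewise smooth with $S_t$ continuous. Moreover, $S_t$, $S_x$, and $\sum_\xi\delta(t,\xi)$ tend to zero uniformly as $t\to0$.

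Given these, set $\dot u=-S_x$, $\sigma=(1-S_t)\mathbf e_1$, $F=(1+\int_0^t\lambda\di s)\mathbf e_1$, and $j=\delta$ on the dyadic planes. Then \eqref{E1} gives \eqref{motion}, and \eqref{E2} gives \eqref{law} and \eqref{strength}. Integration by parts gives equality in \eqref{energy}. The data overload the body, since the spatial mean of $\sigma^e$ equals that of $F$. A regular plastic solution for $t\ge0$ is $\bar u=0$, $\bs=\mathbf e_1$, $\bar p=F-\mathbf e_1$.

\emph{Step 2: The doubling profile.} Choose $a\in C^\infty(\R;[0,1])$ with $a=0$ on $(-\infty,-s_0]$ for some $s_0\ge1$, and $a=1$ on $[0,\infty)$. Put $\phi(s):=\int_{-\infty}^s(s-r)a(r)\di r$. For the function $\min\{\exp s,1\}$ in place of $a$ we would have $\phi=a$ for $s\le0$ and $\phi=1+s+s^2/2$ for $s\ge0$. Approximating this function, we can arrange that $|a-\phi|\le\frac1{10}$ for $s\le\frac1{20}$ and $\phi\ge1$ for $s\ge\frac1{40}$. Let $\chi$ be smooth and nonincreasing, equal to $1$ for $s\le\frac1{40}$ and to $0$ for $s\ge\frac1{20}$. Then $b:=\chi(a-\phi)/8$ satisfies
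\begin{equation}\label{profile}
|b|\le\tfrac1{80},\qquad 8b'-a'+\phi'\ge0,\quad\text{with equality for }s\le0 .
\end{equation}

\emph{Step 3: Construction.} For large $k$ put
\[
\ell_k:=2^{-k},\qquad t_k:=1/k,\qquad\omega_k:=\sqrt{8/\ell_k},\qquad J_k:=\{|t-t_k|\le s_0/\omega_k\}.
\]
Let $a_k(t)$, $b_k(t)$ be the values of $a$, $b$ at $\omega_k(t-t_k)$. Choose a smooth nondecreasing $\gamma>0$ on $(0,\infty)$ with $\gamma=\exp(-k^2)$ on $J_k$ and $|(\log\gamma)^{(i)}|\le C_ik^{2i+1}$ on $[t_{k+1},t_k]$ for $i\ge1$. Set $\gamma_k:=\gamma(a_k-a_{k-1})\ge0$.

Let $Q_k$ be the $\ell_k$-periodic function equal to $-\frac12x(\ell_k-x)$ on $[0,\ell_k]$. Fix a smooth $1$-periodic function $\varrho$ with $\varrho(x)=x$ near $0$ and $\varrho(\frac12)=0$. For $k_0$ large and $0<t\le t_{k_0}$ define, with sums over $k\ge k_0$,
\begin{gather*}
\tilde\gamma_k(t,x):=\frac12\int_{-1}^1\gamma_k\big(t+r\ell_k\varrho(x/\ell_k)\big)\di r,\qquad\delta(t,\xi):=\sum_{k\colon\xi\in\ell_k\Z}\ell_k\int_0^t\gamma_k\di s,\\
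S(t,x):=\int_0^t\delta(s,0)\di s+\sum_k\Big(\tilde\gamma_kQ_k+\gamma\,\ell_k^2\,b_k\sin^2(\pi x/\ell_k)\Big).
\end{gather*}
Near $x=0$ we have $Q_k=\frac12x^2-\frac12\ell_k|x|$ and $|x|\tilde\gamma_k=\frac12\int_{t-|x|}^{t+|x|}\gamma_k$. The operator $\partial_{xx}-\partial_{tt}$ maps the latter function to $2\gamma_k(t)\mathbf d_0$. Hence \eqref{E1} holds with a function $\lambda$ that is smooth for $t>0$.

Let $I_k:=[\frac12(t_{k+1}+t_k),\frac12(t_k+t_{k-1})]$. On $I_k$ only the terms with indices $k$ and $k+1$ of the sum in $S$ are present, and $\gamma_k=\gamma a_k$, $\gamma_{k+1}=\gamma(1-a_k)$. The $i$-th derivatives of these two functions are $O(\gamma\ell_k^{-i/2})$, while $Q_k=O(\ell_k^2)$ and $Q_k'=O(\ell_k)$. Thus, on $I_k$,
\begin{equation}\label{approx}
\lambda=\gamma\big(1+2\pi^2b_k\cos(2\pi x/\ell_k)+O(\ell_k^{1/2})\big)>0,\qquad S_t=\delta(t,0)+O(\gamma\ell_k^{3/2}).
\end{equation}
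The derivatives of $\lambda$ of order $i$ are $O(\gamma\ell_k^{-i-2})$ on $I_k$, so they tend to zero as $k\to\infty$. Also $S_x=O(\gamma\ell_k)$ and $\sum_\xi\dot\delta(t,\xi)=\gamma$. It remains to check \eqref{E2} for $t\in I_k$.

\emph{Step 4: The cohesive law.} If $\xi\in\ell_k\Z$, then $S_t(t,\xi)=\delta(t,0)=\delta(t,\xi)$.

If $\xi\in\ell_{k+1}\Z\setminus\ell_k\Z$, then $\dot\delta(t,\xi)=\ell_{k+1}\gamma(1-a_k)$ vanishes for $t\ge t_k$, and
\[
S_t(t,\xi)-\delta(t,\xi)=\ell_k^2\,\partial_t\big(\gamma(b_k-\tfrac18a_k)\big)+\ell_k\int_0^t\gamma a_k\di s .
\]
Up to the end of $J_k$ this equals $\frac18\gamma\ell_k^2\omega_k(8b'-a'+\phi')$, evaluated at $\omega_k(t-t_k)$. By \eqref{profile} it is nonnegative, and it is zero for $t\le t_k$. After $J_k$ it is at least $\gamma(c\ell_k^{3/2}-Ck^3\ell_k^2)>0$.

All other cracks have stopped by the time $t_{k+1}$, with opening at most $\delta(t_{k+1},0)$. Moreover,
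\[
\delta(t,0)-\delta(t_{k+1},0)\ge\ell_{k+1}\int_{t_{k+1}}^t\gamma\di s\ge c\,k^{-3}\ell_k\gamma(t).
\]
By \eqref{approx}, it follows that $\delta(t_{k+1},0)\le S_t\le1$ for all $x$, provided $k_0$ is large. This proves \eqref{E2}.
\end{proof}

\end{document}
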